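\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\providecommand{\abs}[1]{\left\lvert#1\right\rvert}

\begin{document}
\title{The strength of designs with few distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $t$-designs with $s$ distances in spheres and projective spaces of dimension at least $2$. Our Main Theorem bounds $s$ by an absolute constant whenever $t\geq 2s-2$. In particular, a sharp configuration in the sense of Cohn and Kumar has at most $25$ distances, whatever the dimension. More generally, we improve the inequality $t\leq 2s$ of Delsarte, Goethals and Seidel to $t\leq(1+o(1))s$, uniformly in the space, and to $t\leq s+O(\log s)$ when the distances are rational. The proof adapts the method by which Franc and Mason classified vertex operator algebras of rank $3$. We attach to a design a differential equation of hypergeometric type, and we show that its local exponents cannot supply the $p$-adic denominators that a design of large strength would require.
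\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of the Main Theorem}

One of the oldest questions about spherical designs is how accurately a finite set can imitate the sphere when only a few distances occur among its points. The sets that do this best include the roots of $E_8$ and the minimal vectors of the Leech lattice. All known examples of this kind, apart from regular polygons, have very few distances, and one would like to know whether this is forced.

We first fix some notation. Throughout, $\cM$ is a sphere, or a real, complex, quaternionic or octonionic projective space, of real dimension \emph{at least $2$}. We measure distance by
\[
z(x,y)=\tfrac12\left(1-\langle x,y\rangle\right)\ \text{ on spheres},\qquad z(x,y)=1-\abs{\langle x,y\rangle}^2\ \text{ on projective spaces}.
\]
Invariantly, $z=\sin^2(\vartheta/2)$, where $\vartheta$ is the geodesic distance and the diameter is $\pi$. A nonempty finite set $X\subseteq\cM$ is a \emph{$t$-design} if every polynomial function of degree at most $t$ has the same average over $X$ as over $\cM$. The \emph{distances} of $X$ are the numbers $z(x,y)$ for distinct $x,y\in X$, and $s$ denotes how many there are. The basic inequality, due to Delsarte, Goethals and Seidel \cite{DGS} (see \cite{Hoggar} for projective spaces), is
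\begin{equation}\label{eq:dgs}
t\leq 2s.
\end{equation}

The designs that come close to equality are remarkable. If $t\geq 2s-2$ then $X$ is called a \emph{Delsarte code}, and it carries a $Q$-polynomial association scheme. If $t\geq 2s-1$ then $X$ is a \emph{sharp configuration}, and Cohn and Kumar \cite{CK} proved that it minimizes energy for every completely monotonic potential. Every code that attains the bound of Levenshtein \cite{Lev} is a Delsarte code. Classifying these sets is a long-standing problem, for which we refer to the survey \cite{BB}. To our knowledge it has remained open whether their strength $t$ is bounded at all. We show that it is, and that the constant $2$ in \eqref{eq:dgs} can be halved asymptotically.

\begin{thm}[Main Theorem]\label{thmmain}
Let $X\subseteq\cM$ be a $t$-design with $s\geq2$ distances. Then the following hold:
\begin{enumerate}
\item[(a)] If $t\geq 2s-2$ then $t\leq s+24$. Thus a Delsarte code has $s\leq 26$ and $t\leq 50$, and a sharp configuration has $s\leq 25$.
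\item[(b)] If the distances are rational then $t\leq s+16\lfloor\log_3s\rfloor+7$.
\item[(c)] If $s\geq 89$ then $t\leq (9s+2)/5$.
\item[(d)] In all cases
\[
t-s\leq\max\left\{8\sqrt s\,(1+\log_3s),\ 2+(s+1)\left(\frac{2}{\log_3s}\right)^{1/4}\right\}.
\]
In particular $t\leq(1+o(1))s$ as $s\to\infty$, uniformly in $\cM$.
\end{enumerate}
\end{thm}

\begin{rmk}
The circle has to be excluded, since the regular $(2s+1)$-gon has $t=2s$. We do not claim that the constants in (a) are optimal. The largest value of $s$ among the Delsarte codes known to us is $6$ (cf.\ Table \ref{Table1}), and the classification of those with small $s$ remains open.
\end{rmk}

The arithmetic core of the proof is a statement about quadrature formulas, and for these it is essentially best possible.

\begin{thm}\label{thmquad}
Let $\alpha,\beta>-1$ be rational, and let $p$ be a prime dividing neither denominator. If a quadrature formula for the weight $z^\alpha(1-z)^\beta$ on $[0,1]$ has $r$ nodes, all rational, and is exact for polynomials of degree at most $t$, then
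\[
t\leq r+4(p+1)\lfloor\log_pr\rfloor+4p-6.
\]
\end{thm}

With real nodes Gauss attains $t=2r-1$, while any $r$ rational nodes give $t\geq r-1$ by interpolation. So rational nodes can improve on interpolation by at most a logarithmic amount.

The closest predecessor of Theorem \ref{thmmain} is the theorem of Bannai and Damerell \cite{BD} on \emph{tight} spherical designs. These are the designs with $t=2s$, together with the antipodal ones with $t=2s-1$, and they exist only for $t\leq5$, $t=7$ and $t=11$. Projective analogues were obtained by Bannai and Hoggar \cite{BH}. The distances of a tight design are the zeros of a single Jacobi polynomial, whereas those of a general Delsarte code involve up to two further free parameters. For spherical Delsarte codes, Martin and Williford \cite{MW} give a bound on $s$ that depends on the dimension. Suda \cite{Suda} bounded the strength when the association scheme is also $P$-polynomial. Boyvalenkov, Nozaki and Safaei \cite{BNS} proved that for $s\geq 3$ the distances are rational, except for the icosahedron.

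Quadrature with rational nodes goes back to Hausdorff's work on Waring's problem \cite{Haus}. Sawa and Uchida \cite{SU1,SU2} ruled out rational nodes in many cases with $t$ very close to $2r$, for several fixed classical weights. Recently Deng \cite{Deng} proved Stieltjes' irreducibility conjecture for Legendre polynomials, and Nguyen-Dang \cite{ND} determined the Galois groups of the Legendre and Kaneko--Zagier polynomials. These last results concern individual Jacobi polynomials with fixed parameters. We need less than irreducibility, but we need it for arbitrary combinations of many Jacobi polynomials, uniformly in the parameters.

Our strategy is taken from Franc and Mason \cite{FM}. They replace a vertex operator algebra by a differential equation that turns out to be hypergeometric. The coefficients of its solutions are rational functions of the local exponents, and most exponents are eliminated by $p$-adic denominators. For designs, the hypergeometric case is the tight one. In general the equation acquires apparent singularities, and the new point is to estimate the denominators without knowing where these are. We proceed as follows:
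\begin{enumerate}
\item In Section \ref{s:designs} we show that the distances generate a number field whose degree is bounded in terms of $s/(t-s)$.
\item In Section \ref{s:equation} we construct the differential equation. The distances are the zeros of a polynomial solution, and there are at most $2s-t$ apparent singularities.
\item In Section \ref{s:local} we show that a $p$-adic residue disc contains almost as many apparent singularities as distances. Lemma \ref{lemdenom} does this unless a local exponent is $p$-adically very close to a small integer. Proposition \ref{propsing} treats that remaining case.
\item In Section \ref{s:proofs} we sum over the residue discs and deduce both theorems. For designs, only the primes $3$ and $5$ are used.
\end{enumerate}

The estimates in Section \ref{s:local} are proved from scratch. They are related in spirit to the bounds of Dwork and Robba \cite{DR} for solutions of $p$-adic differential equations, and to Lenstra's count of $p$-adic zeros of lacunary polynomials \cite{Lenstra}.

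\begin{table}[h]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}\hline
$X$&$\cM$&$s$&$t$&field of distances\\ \hline
icosahedron&$S^2$&$3$&$5$&$\QQ(\sqrt5)$\\
$600$-cell&$S^3$&$8$&$11$&$\QQ(\sqrt5)$\\
roots of $E_8$&$S^7$&$4$&$7$&$\QQ$\\
Leech minimal vectors&$S^{23}$&$6$&$11$&$\QQ$\\ \hline
\end{tabular}
\medskip
\caption{Some designs with $t>s$}\label{Table1}
\end{table}

\section{Background on designs}\label{s:designs}

\subsection{The invariants $a$, $b$, $d$}
We recall some standard facts, which may be found in \cite{DGS,Hoggar,Lev}. Put $a=\frac12\dim\cM-1$, so that $a\geq0$. Put $b=a$ for spheres, and $b=-\frac12,0,1,3$ for real, complex, quaternionic and octonionic projective spaces respectively. For fixed $x$ and uniformly distributed $y\in\cM$, the number $z(x,y)$ has density proportional to $z^a(1-z)^b$ on $[0,1]$.

Let $\cH_0,\cH_1,\ldots$ be the eigenspaces of the Laplacian. The polynomial functions of degree at most $t$ are the elements of $\cH_0+\cdots+\cH_t$, and $\cH_k\cH_l\subseteq \cH_0+\cdots+\cH_{k+l}$. With $\lambda=a+b+1$, the reproducing kernel of $\cH_l$ is $Z_l(z(x,y))$, where
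\[
Z_l(z)=h_l\cdot{}_2F_1(-l,l+\lambda;a+1;z),\qquad h_l=\dim\cH_l=\frac{(2l+\lambda)(\lambda)_l(a+1)_l}{\lambda\, l!\,(b+1)_l}.
\]
The $Z_l$ are orthogonal polynomials with rational coefficients. Because $a\geq0$, we have
\begin{equation}\label{eq:incr}
\frac{h_{l+1}}{h_l}=\frac{2l+\lambda+2}{2l+\lambda}\cdot\frac{l+a+1}{l+1}\cdot\frac{l+\lambda}{l+b+1}>1.
\end{equation}
This is the only point at which the circle behaves differently.

For the rest of this Section, $X$ is a $t$-design with distances $z_1,\ldots,z_s\in(0,1]$, and
\[
d=t-s.
\]
Theorem \ref{thmmain} is trivial if $d\leq 0$, so we assume $d\geq1$. By \eqref{eq:dgs} we have $d\leq s$.

\begin{lem}\label{lemorth}
Let $G=\prod(z-z_i)$, the product being over the distances other than $1$. Put $\alpha=a+1$. Put $\beta=b+1$ if $1$ is a distance, and $\beta=b$ otherwise. Then
\begin{equation}\label{eq:orth}
\int_0^1G(z)\,z^j\,z^\alpha(1-z)^\beta\,dz=0\qquad(0\leq j<d).
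\end{equation}
\end{lem}
\begin{proof}
Fix $x\in X$ and let $f=z^{j+1}\prod_{i=1}^s(z-z_i)$, which has degree at most $t$. The function $y\mapsto f(z(x,y))$ vanishes on $X$, so its average over $\cM$ is zero.
\end{proof}

\subsection{The field of distances}
Let $F=\QQ(z_1,\ldots,z_s)$. The next result extends the rationality arguments of \cite{BD,BNS} to a range in which no association scheme is available.

\begin{prop}\label{propfield}
The field $F$ is a number field, and the following hold:
\begin{enumerate}
\item[(a)] If $5t\geq 9s+3$ then $F=\QQ$.
\item[(b)] If $d\geq3$ then $[F:\QQ]\leq\left(\frac{s+1}{d-2}\right)^4$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cA$ be the space of complex matrices indexed by $X$ whose $(x,y)$ entry depends only on $z(x,y)$. It consists of symmetric matrices and has dimension $s+1$. It has a basis of $0$--$1$ matrices, so it is stable under $\Aut(\CC)$ acting on entries. Put
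\[
E_l=\abs{X}^{-1}\bigl(Z_l(z(x,y))\bigr)_{x,y\in X}.
\]
Since $Z_0,\ldots,Z_s$ span the polynomials of degree at most $s$, the matrices $E_0,\ldots,E_s$ span $\cA$. If $k+l\leq t$, the design property and the reproducing property give $E_kE_l=0$ for $k\neq l$, and $E_kE_l=E_l$ for $k=l$.

Call a nonzero idempotent $E\in\cA$ \emph{primitive} if $\cA E=\CC E$. The preceding relations show that $E_l$ is primitive for $0\leq l\leq d$. If $E$ and $E'$ are primitive, then $EE'$ is a multiple of $E'$. It is also a multiple of $E$, because it is the transpose of $E'E$. Hence $E=E'$ or $EE'=0$. The primitive idempotents are therefore linearly independent, and there are at most $s+1$ of them.

The group $\Aut(\CC)$ permutes the primitive idempotents. So for $l\leq d$ the entries of $E_l$ generate a number field $F_l$, whose degree $D_l$ is the size of the orbit of $E_l$. In particular $F=F_1$ is a number field. The trace of $E_l$ is the integer $h_l$, so the orbits are disjoint by \eqref{eq:incr}. Thus
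\begin{equation}\label{eq:orbits}
D_0+D_1+\cdots+D_d\leq s+1.
\end{equation}

Next we claim that any four consecutive fields $F_l,\ldots,F_{l+3}$ generate $F$. Consecutive orthogonal polynomials have no common zero, so for each $i$ there is $j\in\{l+1,l+2\}$ with $Z_j(z_i)\neq0$. The three-term recurrence writes $z_iZ_j(z_i)$ as a rational linear combination of $Z_{j-1}(z_i)$, $Z_j(z_i)$ and $Z_{j+1}(z_i)$. This proves the claim.

The set $\{0,\ldots,d\}$ contains $B=\lfloor(d+1)/4\rfloor$ disjoint blocks of four consecutive integers. By \eqref{eq:orbits}, at most $s-d$ of the $D_l$ exceed $1$. The hypothesis of (a) says that $d\geq4(s-d)+3$, so that $B>s-d$. Then some block has all $D_l=1$, which gives (a). For (b), there is a block in which the mean of the $D_l$ is at most $(s+1)/(4B)\leq(s+1)/(d-2)$. The product of these four $D_l$ bounds $[F:\QQ]$, and it is at most the fourth power of their mean.
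\end{proof}

\section{The differential equation}\label{s:equation}

In this Section and the next we forget about $X$ and keep only the following data: rational numbers $\alpha,\beta>-1$, a number field $F\subseteq\CC$, and a monic polynomial $G$ of degree $n$ with distinct zeros in $F\setminus\{0,1\}$ that satisfies \eqref{eq:orth} for some $d\geq1$. Put
\[
w=z^\alpha(1-z)^\beta,\qquad\sigma=z(1-z),\qquad\tau=\alpha-(\alpha+\beta)z,
\]
so that $w'/w=\tau/\sigma$. Near a point other than $0$ and $1$, we interpret $w$ as any nonzero formal power series solution of this equation. The vanishing of the residues below is then an algebraic condition. It is independent of the choice of $w$ and of the local coordinate, and it persists in any field containing $F$.

The following construction is classical in the theory of quasi-orthogonal polynomials; cf.\ \cite{Shohat}.

\begin{prop}\label{proprho}
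There is a nonzero polynomial $\rho\in F[z]$ of degree at most $n-d$ such that the differential
\[
\omega=\frac{\rho(z)\,dz}{z^{\alpha+1}(1-z)^{\beta+1}G(z)^2}
\]
has residue zero at every zero of $G$.
\end{prop}
\begin{proof}
Let $\mu$ be the probability measure on $[0,1]$ proportional to $w\,dz$. Its moments are $\mu_j=(\alpha+1)_j/(\alpha+\beta+2)_j$. Consider the formal series
\[
W=\sum_{j\geq0}\mu_jz^{-j-1}=z^{-1}\,{}_2F_1(1,\alpha+1;\alpha+\beta+2;z^{-1}).
\]
The relation $(j+\alpha+\beta+2)\mu_{j+1}=(j+\alpha+1)\mu_j$ gives $\sigma W'-\tau W=\alpha+\beta+1$. Write $GW=Q+R$, where $Q\in F[z]$ and
\[
R=\sum_{j\geq0}\left(\int G(y)\,y^j\,d\mu(y)\right)z^{-j-1}.
\]
The series $R$ is nonzero because $\int\abs{G}^2d\mu>0$. By \eqref{eq:orth} its leading term is $Cz^{-j-1}$ for some $j\geq d$ and $C\neq 0$.

Put $\varphi=R/G=W-Q/G$ and $\rho=G^2(\sigma\varphi'-\tau\varphi)$. On one hand
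\[
\rho=(\alpha+\beta+1)G^2-\sigma(Q'G-QG')+\tau QG
\]
is a polynomial. On the other hand its leading term is $(n+j+1+\alpha+\beta)Cz^{n-j}$, and this coefficient is nonzero. So $\deg\rho=n-j\leq n-d$. Finally,
\[
\omega=\frac{(\alpha+\beta+1)\,dz}{\sigma w}-\left(\frac{Q}{wG}\right)'dz.
\]
The first term is regular at the zeros of $G$, and the second is exact.
\end{proof}

\begin{rmk}
The functions $G$ and $R/w$ have Wronskian $\rho/(\sigma w)$. They span the solutions of a second order equation that is singular at $0,1,\infty$ and has apparent singularities at the other zeros of $\rho$. When $\rho$ is constant this is the hypergeometric equation, and $G$ is a multiple of ${}_2F_1(-n,n+\alpha+\beta+1;\alpha+1;z)$. This case corresponds to the monic equations of \cite{FM}.
\end{rmk}

\section{$p$-adic restrictions}\label{s:local}

\subsection{Some generalities}
Let $p$ be a prime with $\alpha,\beta\in\ZZ_p$, and let $K$ be the completion of $F$ at a prime above $p$. Write $\cO$ for its ring of integers, $q$ for the size of its residue field and $\varepsilon$ for its ramification index. Let $\nu$ be the valuation with $\nu(K^\times)=\ZZ$, and put $\abs{x}=\delta^{\nu(x)}$, where $\delta=p^{-1/\varepsilon}$. We set $\Lambda(0)=0$ and
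\[
\Lambda(m)=\max_{1\leq i\leq m}\nu(i)=\varepsilon\lfloor\log_pm\rfloor\qquad(m\geq1).
\]

Let $\cB=\cO[[u]][1/p]$ be the ring of bounded power series. A nonzero element of $\cB$ has finitely many zeros in the open unit disc of $\CC_p$, and we always count zeros with multiplicity. We use the following standard facts \cite[Chapter 6]{Robert}.

For $f=\sum a_lu^l\in\cB[1/u]$ and $0<r\leq1$, put $\abs{f}_r=\max\abs{a_l}r^l$. This norm is multiplicative, so it extends to quotients. For $f\neq0$ the function $\log\abs{f}_r$ is continuous and piecewise linear in $\log r$, and it is convex if $f\in\cB[1/u]$. Call $r\in(0,1)$ \emph{generic} if $r\notin p^{\QQ}$. For generic $r$, a nonzero quotient $f$ has a Laurent expansion on an annulus containing $\abs{u}=r$. Exactly one term of this expansion has the maximal size $\abs{f}_r$. Its exponent, denoted by $\ind_rf$, is the slope of $\log\abs f_r$, and it equals the number of zeros minus the number of poles of $f$ in $\abs u<r$.

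Let $\theta=u\,d/du$. For $\gamma\in\ZZ_p$ the operator $\theta-\gamma$ multiplies the term in $u^l$ by $l-\gamma$. Hence, for generic $r$,
\begin{equation}\label{eq:theta}
\abs{\ind_rf-\gamma}\cdot\abs f_r\leq\abs{(\theta-\gamma)f}_r\leq\abs f_r.
\end{equation}

We work with two kinds of discs in $\PP^1(\CC_p)$.
\begin{itemize}
\item An \emph{ordinary disc} is a disc $\abs{z-z_0}<\abs\xi$, with $z_0\in K$ and $\xi\in K^\times$, that contains neither $0$ nor $1$.
\item A \emph{singular disc} is one of $\abs z<\abs\xi$, $\abs{1-z}<\abs\xi$ or $\abs{1/z}<\abs\xi$, with $0\neq\xi\in\cO$.
\end{itemize}
For such a disc $D$, let $m(D)$ and $e(D)$ be the numbers of zeros in $D\setminus\{\infty\}$ of $G$ and $\rho$ respectively. The \emph{defect} of $D$ is
\[
\dft(D)=m(D)-e(D).
\]

\begin{lem}\label{lemnormal}
Let $D$ be an ordinary or singular disc, and put $m=m(D)$. There is a coordinate $u$ over $K$ identifying $D$ with $\abs u<1$, in which the zeros $u_1,\ldots,u_m$ of $G$ in $D$ satisfy $0<\abs{u_i}\leq\delta$. There are also $\gamma\in\ZZ_p$ and $H\in\cB$ with $\abs H_1=1$ such that, with $g=\prod(u-u_i)$, the differential
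\[
u^{-\gamma-1}\,\frac{H}{g^2}\,du
\]
has residue zero at each $u_i$. Moreover:
\begin{enumerate}
\item[(a)] If $D$ is ordinary, then $\gamma=0$ and $H$ has $e(D)+1$ zeros in $\abs u<1$.
\item[(b)] If $D$ is singular, then $H$ has $e(D)$ zeros in $\abs u<1$, and $\gamma$ depends only on which of $0,1,\infty$ lies in $D$.
\end{enumerate}
\end{lem}
\begin{proof}
We rewrite $\omega$ up to a constant factor. Note that $(1-cu)^y$ is a unit of $\cO[[u]]$ for all $c\in\cO$ and $y\in\ZZ_p$. So the factors of $\omega$ that come from $0$, $1$ and the zeros of $G$ are such units whenever these points lie outside $D$.

If $D$ is ordinary, choose its centre $z_0\in K$ with $G(z_0)\neq0$ and put $u=(z-z_0)/\xi$. Take $\gamma=0$, and let $H$ be $u\rho$ times a unit of $\cB$.

If $D$ is singular, put $u=z/\xi$, $(1-z)/\xi$ or $1/(\xi z)$. In the first two cases $\gamma=\alpha$ and $\gamma=\beta$ respectively, and $H$ is $\rho$ times a unit. In the third case $\gamma=\deg\rho-2n-\alpha-\beta-1$, and $H$ is $u^{\deg\rho}\rho$ times a unit.

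In every case the $u_i$ are nonzero elements of $K$ with $\abs{u_i}<1$, so $\abs{u_i}\leq\delta$.
\end{proof}

The residue condition can be restated. If the principal part of $H/g^2$ at $u_i$ is $A_i(u-u_i)^{-2}+B_i(u-u_i)^{-1}$, the condition says that $u_iB_i=(\gamma+1)A_i$. This is exactly the statement that the principal part equals $(\theta-\gamma)\bigl(c_i/(u-u_i)\bigr)$, with $c_i=-A_i/u_i$. Summing over $i$, we obtain
\begin{equation}\label{eq:split}
\frac H{g^2}=(\theta-\gamma)\psi+h,\qquad\psi=\sum_{i=1}^m\frac{c_i}{u-u_i}=\frac Pg,
\end{equation}
where $P$ is a polynomial of degree less than $m$, and $h\in\cB$. On the annulus $\delta<\abs u<1$ the series $\psi$ involves only negative powers of $u$. So on this annulus \eqref{eq:split} is the decomposition of $H/g^2$ into negative and nonnegative powers.

\subsection{Denominators, and the ordinary discs}
A hypergeometric series can have many zeros near the origin only if its denominators $(\gamma+1)_m$ are highly divisible by $p$. The next Lemma is the corresponding statement in the presence of apparent singularities.

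\begin{lem}\label{lemdenom}
In the notation of Lemma \ref{lemnormal}, suppose that $H$ has $e$ zeros in $\abs u<1$, and that $k=m-e$ is positive. Then $\nu(\gamma+M)\geq k$ for some integer $M$ with $1\leq M\leq m$.
\end{lem}
\begin{proof}
Let $r\in(\delta,1)$ be generic. Then $\ind_r(H/g^2)\leq e-2m<0$. So the dominant term of $H/g^2$ belongs to $(\theta-\gamma)\psi$, and
\[
\abs{(\theta-\gamma)\psi}_r=\abs{H/g^2}_r.
\]
In particular $P\neq0$, and $-m\leq\ind_r\psi\leq-1$. Put $\kappa=\min_{1\leq i\leq m}\abs{\gamma+i}$. Applying \eqref{eq:theta} to $\psi$ and multiplying by $\abs g_r$ gives
\[
\kappa\abs P_r\leq\abs{H/g}_r\leq\abs P_r.
\]
By continuity this holds for all $r\in[\delta,1]$. Since $\abs H_\delta\geq\delta^e$ and $\abs g_\delta=\delta^m$, we have
\begin{equation}\label{eq:ends}
\abs{H/g}_\delta\geq\delta^{-k},\qquad\abs{H/g}_1=1.
\end{equation}
Therefore $\kappa\delta^{-k}\leq\kappa\abs P_\delta\leq\kappa\abs P_1\leq1$, so that $\kappa\leq\delta^k$.
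\end{proof}

\begin{cor}\label{corord}
An ordinary disc $D$ satisfies $\dft(D)\leq1+\Lambda(m(D))$.
\end{cor}
\begin{proof}
If $\dft(D)\geq2$, apply Lemma \ref{lemdenom} with $\gamma=0$ and $k=\dft(D)-1$.
\end{proof}

Let $\eta$ denote the largest defect of an ordinary disc. Some ordinary discs contain no zeros at all, so
\begin{equation}\label{eq:eta}
0\leq\eta\leq1+\Lambda(n).
\end{equation}

\subsection{The singular discs}
For a singular disc, Lemma \ref{lemdenom} is not enough. The exponent $\gamma$ depends on the dimension of $\cM$, so it can be $p$-adically as close to a negative integer as one likes. However, among the integers that matter, only one can be so close. We remove the corresponding term from $\psi$, and we use the fact that the zeros of $G$ on any one circle occupy at most $q-1$ ordinary discs.

\begin{prop}\label{propsing}
A singular disc $D$ satisfies $\dft(D)\leq3\Lambda(m(D))+(q-1)\eta$.
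\end{prop}
\begin{proof}
Use the notation of Lemma \ref{lemnormal} and \eqref{eq:split}. Put $e=e(D)$, $k=m-e$ and $\Lambda=\Lambda(m)$. We may assume that $k>\Lambda$. By Lemma \ref{lemdenom} there is $M$ with $1\leq M\leq m$ and $\nu(\gamma+M)>\Lambda$. It follows that, for integers $i$,
\begin{equation}\label{eq:nonres}
\nu(\gamma+i)=\nu(i-M)\leq\Lambda\qquad\text{if } i\neq M \text{ and } 1\leq i\leq M+m.
\end{equation}
Let $r_0\leq\delta$ be the least radius such that the closed disc $\abs u\leq r_0$ contains at least $M$ of the $u_i$. Then $r_0\in\abs{K^\times}$. Let $m'$ and $e'$ be the numbers of zeros of $g$ and $H$ in this closed disc.

\medskip\noindent\emph{Step 1: $m'-e'\leq\Lambda+(q-1)\eta$.}
The open disc $\abs u<r_0$ is a singular disc with the same $\gamma$, and it contains fewer than $M$ zeros of $G$. By Lemma \ref{lemdenom} and \eqref{eq:nonres}, its defect is at most $\Lambda$. The points of $K$ on the circle $\abs u=r_0$ lie in $q-1$ disjoint discs $\abs{u-u_0}<r_0$. Each of these is an ordinary disc contained in the circle, and so has defect at most $\eta$. Adding these contributions proves Step 1.

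\medskip
Now let $C$ be the coefficient of $u^{-M}$ in the expansion of $\psi$ on $\delta<\abs u<1$. Put
\[
\psi_1=\psi-Cu^{-M}=P_1/g,\qquad h_*=h-(M+\gamma)Cu^{-M}.
\]
Then $P_1$ is a Laurent polynomial whose exponents are at least $-M$, and
\[
H/g^2=(\theta-\gamma)\psi_1+h_*.
\]
The series $h_*$ consists of those terms of $H/g^2$, expanded on $\delta<\abs u<1$, whose exponent is nonnegative or equal to $-M$. Their coefficients lie in $\cO$ because $\abs{H/g^2}_1=1$. Hence
\begin{equation}\label{eq:hstar}
\abs{h_*}_r\leq r^{-M}\qquad(0<r<1).
\end{equation}

\medskip\noindent\emph{Step 2: for all $r\in[r_0,1]$ we have}
\begin{equation}\label{eq:compare}
\delta^\Lambda\abs{P_1}_r\leq\abs{H/g}_r\leq\abs{P_1}_r.
\end{equation}
By continuity it suffices to treat generic $r$.

Suppose first that $\delta<r<1$. Then $\ind_r(H/g^2)\leq e-2m<-M$, so the dominant term of $H/g^2$ is not in $h_*$. Thus $\abs{(\theta-\gamma)\psi_1}_r=\abs{H/g^2}_r$. The index $\ind_r\psi_1$ lies between $-M-m$ and $-1$, and it differs from $-M$ by the choice of $C$. So \eqref{eq:theta} and \eqref{eq:nonres} give \eqref{eq:compare}.

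Together with \eqref{eq:ends}, this shows that $\abs{P_1}_\delta\geq\delta^{-k}$ and $\abs{P_1}_1\leq\delta^{-\Lambda}$. So, as a function of $\log r$, the convex function $\log\abs{P_1}_r$ has mean slope at most $\Lambda-k<0$ on $[\delta,1]$. By convexity,
\begin{equation}\label{eq:slope}
\ind_rP_1\leq\Lambda-k<0\quad\text{and}\quad\abs{P_1}_r\geq\delta^{-k}\qquad\text{for generic }r<\delta.
\end{equation}

Suppose next that $r_0<r<\delta$. Then $-M\leq\ind_rP_1\leq-1$ and $M\leq\ind_rg\leq m$. Hence $-M-m\leq\ind_r\psi_1<-M$, and \eqref{eq:theta} and \eqref{eq:nonres} give
\[
\delta^\Lambda\abs{\psi_1}_r\leq\abs{(\theta-\gamma)\psi_1}_r\leq\abs{\psi_1}_r.
\]
Also $\abs g_r\leq r^M$. So \eqref{eq:slope} and \eqref{eq:hstar} yield
\[
\abs{(\theta-\gamma)\psi_1}_r\geq\delta^{\Lambda-k}r^{-M}>\abs{h_*}_r.
\]
Therefore $\abs{(\theta-\gamma)\psi_1}_r=\abs{H/g^2}_r$ once more, and \eqref{eq:compare} follows.

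\medskip\noindent\emph{Step 3: $k\leq2\Lambda+m'-e'$.}
Consider the range $r_0\leq r\leq r_0/\delta$. By convexity the mean slope of $\log\abs{P_1}_r$ on this range is at most its mean slope on $[\delta,1]$, hence at most $\Lambda-k$. By \eqref{eq:compare}, the mean slope of $\log\abs{H/g}_r$ on the same range is at most $2\Lambda-k$. No element of $K$ has absolute value strictly between $r_0$ and $r_0/\delta$. So for generic $r$ in this range we have $\ind_rg=m'$, while $\ind_rH\geq e'$. Hence $e'-m'\leq2\Lambda-k$.

\medskip
The Proposition follows from Steps 1 and 3.
\end{proof}

\section{Adding up the defects}\label{s:proofs}

We first combine the local estimates.

\begin{thm}\label{thmzeros}
With the notation of Sections \ref{s:equation} and \ref{s:local}, the following hold:
\begin{enumerate}
\item[(a)] $d\leq4(q+1)\varepsilon\lfloor\log_pn\rfloor+4q-5$.
\item[(b)] If $K=\QQ_5$ and $n-d\leq2$, then $d\leq24$.
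\end{enumerate}
\end{thm}
\begin{proof}
The line $\PP^1(K)$ is covered by $q+1$ disjoint residue discs. Three of them are singular and $q-2$ are ordinary. Together they contain all $n$ zeros of $G$, and at most $\deg\rho\leq n-d$ zeros of $\rho$. Therefore
\begin{equation}\label{eq:sum}
d\leq\sum_D\dft(D).
\end{equation}
By Proposition \ref{propsing} the sum is at most
\[
3\bigl(3\Lambda(n)+(q-1)\eta\bigr)+(q-2)\eta=9\Lambda(n)+(4q-5)\eta.
\]
Now (a) follows from \eqref{eq:eta}.

In case (b) every disc has $e(D)\leq2$. For an ordinary disc with $m=m(D)\geq1$, Corollary \ref{corord} gives $m\leq3+\lfloor\log_5m\rfloor$. This forces $m\leq4$, so that $\Lambda(m)=0$. A second application of the Corollary shows that $\eta\leq1$. For a singular disc with $m\geq1$, Proposition \ref{propsing} now gives $m\leq6+3\lfloor\log_5m\rfloor$. This forces $m<25$, so that $\Lambda(m)\leq1$ and the defect is at most $7$. By \eqref{eq:sum}, $d\leq3\cdot7+3\cdot1=24$.
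\end{proof}

\begin{proof}[Proof of Theorem \ref{thmquad}]
We may assume that $t\geq r$. Applying the quadrature formula to multiples of the node polynomial shows that this polynomial is orthogonal to all polynomials of degree less than $d=t-r+1$. If $0$ or $1$ is a node, remove the corresponding factor and increase $\alpha$ or $\beta$ by $1$. What remains is a polynomial $G$ of degree $n\leq r$ that satisfies \eqref{eq:orth}. Now apply Theorem \ref{thmzeros}(a) with $K=\QQ_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We may assume that $d=t-s\geq1$. Take $G$, $\alpha$, $\beta$ from Lemma \ref{lemorth}, and let $F$ be the field of distances. Then $n\leq s$ and $\alpha,\beta\in\frac12\ZZ$, so every odd prime $p$ is available.

(a) Suppose that $t\geq2s-2$ and $d\geq25$. Then $s\geq25$, so $5t\geq10s-10\geq9s+3$. By Proposition \ref{propfield}(a) we have $F=\QQ$. Since $n-d\leq2s-t\leq2$, Theorem \ref{thmzeros}(b) gives $d\leq24$, a contradiction. Thus $t\leq s+24$. The bounds on $s$ follow because $d\geq s-2$ for a Delsarte code and $d\geq s-1$ for a sharp configuration.

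(b) This is Theorem \ref{thmzeros}(a) with $K=\QQ_3$.

(c) If $5t\geq9s+3$, then $F=\QQ$ by Proposition \ref{propfield}(a). So (b) gives
\[
(4s+3)/5\leq16\lfloor\log_3s\rfloor+7.
\]
For $89\leq s\leq242$ the right side is $71$ and the left side is larger. At $s=243$ we have $(4s+3)/5=195$ and $16\log_3s+7=87$, and from there on the first quantity grows faster than the second. Hence $s\leq88$.

(d) We may assume that $d\geq3$. Put $N=[F:\QQ]$ and complete $F$ at a prime above $3$. Then $q\varepsilon\leq q^\varepsilon\leq3^N$, so Theorem \ref{thmzeros}(a) gives
\[
d\leq8\cdot3^N(1+\log_3s).
\]
If $N\leq\frac12\log_3s$, this is at most $8\sqrt s\,(1+\log_3s)$. Otherwise Proposition \ref{propfield}(b) gives
\[
d-2\leq(s+1)N^{-1/4}\leq(s+1)\left(\frac2{\log_3s}\right)^{1/4}.
\]
This completes the proof of the Main Theorem.
\end{proof}

\end{document}
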